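\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Ground states with arbitrary radiation]
{Ground states with arbitrary $H^1$ radiation for the focusing nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the focusing equation $i\partial_tu+\Delta u+|u|^{p-1}u=0$ on $\R^d$, $d\geq2$, we show that a travelling ground state plus an arbitrary $H^1$ solution of the linear equation is, after modulation of position and phase, the asymptotic state in $H^1$ of some nonlinear solution. Every short-range, energy subcritical power other than $p=1+\frac4d$ is allowed. The linear wave need not be small, localized or symmetric, and nothing is assumed about internal modes or resonances of the ground state. This solves the existence part of the one-soliton final state problem in the energy space. In particular it covers the range $1+\frac2d<p<1+\frac4d$, where the ground state is stable but $H^1$ radiation cannot be treated as a perturbation. The proof combines the weak compactness method of Nakanishi \cite{N} with the coercivity of the action and a topological shooting argument. In two dimensions it requires a weak decay bound that does not depend on the sign of the nonlinearity.
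\end{abstract}

\maketitle

\section{Introduction}

We study the large-time behavior of finite energy solutions of the focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\partial_tu+\Delta u+F(u)=0,\qquad F(u)=|u|^{p-1}u,
\end{equation}
on $\R^d$, $d\geq 2$, with $1<p<1+\frac4{d-2}$ (there is no upper bound if $d=2$). By a solution on an interval $I$ we mean a function $u\in C(I;H^1)\cap C^1(I;H^{-1})$ satisfying \eqref{nls}. The initial-value problem is locally well-posed in this class \cite{Ka,C}, and solutions conserve the mass and the energy,
$$
M(u)=\frac12\int|u|^2\,dx,\qquad E(u)=\frac12\int|\nabla u|^2\,dx-\frac1{p+1}\int|u|^{p+1}\,dx .
$$

Let $U(t)=e^{it\Delta}$. Let $Q$ be the ground state, that is, the positive radial $H^1$ solution of $-\Delta Q+Q=Q^p$, and put $Q_\omega(x)=\omega^{1/(p-1)}Q(\sqrt\omega\,x)$. For $\omega>0$ and $c\in\R^d$, equation \eqref{nls} has the soliton solution
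$$e^{i(c\cdot x/2+(\omega-|c|^2/4)t)}Q_\omega(x-ct).$$
The soliton resolution conjecture predicts that typical bounded solutions separate into solitons and a free wave $U(t)u_+$. With one ground state present, this means that, as $t\to+\infty$,
\begin{equation}\label{E:asymp}
\big\|u(t)-U(t)u_+-e^{i(c\cdot x/2+\theta(t))}Q_\omega(x-y(t))\big\|_{H^1}\to0
\end{equation}
for some $C^1$ functions $y$ and $\theta$ with
\begin{equation}\label{E:param}
y'(t)\to c,\qquad \theta'(t)\to\omega-\tfrac14|c|^2 .
\end{equation}
As in any scattering theory, two questions arise.

\medskip

\noindent\emph{The final state problem}. Given $\omega>0$, $c\in\R^d$ and $u_+\in H^1$, is there a solution satisfying \eqref{E:asymp}--\eqref{E:param}? In other words, does every combination of a ground state and finite energy radiation occur?

\medskip

\noindent\emph{Asymptotic stability}. Does every solution that stays close to the family of solitons satisfy \eqref{E:asymp}--\eqref{E:param} for some $\omega$, $c$ and $u_+$?

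\medskip

This paper is about the first question. Two exponents organize what is known. For $p\leq1+\frac2d$ the nonlinearity is long-range, and nonzero free waves fail to describe the asymptotics even when no soliton is present \cite{St,Ba}. We therefore assume $p>1+\frac2d$. The second exponent is the $L^2$ critical one, $p=1+\frac4d$. Ground states are orbitally stable below it \cite{CL,W2} and unstable above it \cite{BC}.

For $L^2$ supercritical nonlinearities, the Strichartz estimates control the self-interaction of an $H^1$ free wave at large times, and both questions can be approached by linearizing at the soliton. Gustafson--Nakanishi--Tsai \cite{GNT} answered both, for small $H^1$ data, in the case of small solitary waves trapped by a potential in three dimensions. For the ground state of the 3-d cubic equation, scattering on a center-stable manifold was established by Schlag \cite{S}, Beceanu \cite{Be} and Nakanishi--Schlag \cite{NS}. Cuccagna \cite{Cu} allowed internal modes under a Fermi golden rule hypothesis. These works rest on dispersive estimates for the linearized flow, and so on detailed spectral information. Kim \cite{Ki} has recently excluded non-threshold embedded eigenvalues, but this leaves internal modes and threshold resonances to be dealt with. For other equations, C\^ote \cite{Co} prescribed solitons together with a large linear wave, taken in a weighted Sobolev space, for the quartic KdV equation. Krieger--Nakanishi--Schlag \cite{KNS} constructed a center-stable manifold with large radiation for the energy critical wave equation.

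In the $L^2$ subcritical range $1+\frac2d<p<1+\frac4d$ there is a more basic obstacle. The space $H^1$ controls no scale-invariant norm of the free wave, so the perturbative approach fails before a soliton is even introduced. Without a soliton, Nakanishi \cite{N} nevertheless obtained solutions asymptotic to any $L^2$ or $H^1$ free wave when $d\geq3$, by a compactness argument. Holmer--Tzirakis \cite{HT} extended this to the defocusing equation in $H^1(\R^2)$. For randomized or weighted final data, where uniqueness can also be addressed, see \cite{Mu,NY,GSWY}. Without radiation, Martel--Merle \cite{MM} constructed solutions asymptotic to a sum of solitons. We know of no result in this range that places a general finite energy wave next to a ground state of \eqref{nls}.

We prove the following theorem, which covers both ranges.

\begin{theorem}\label{T:main}
Let $d\geq2$, $1+\frac2d<p<1+\frac4{d-2}$ and $p\neq1+\frac4d$. Let $\omega>0$ and $c\in\R^d$.
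\begin{enumerate}
\item For every $u_+\in H^1(\R^d)$ there are $T_0\geq0$, a solution $u$ of \eqref{nls} on $[T_0,\infty)$, and $C^1$ functions $y$, $\theta$ satisfying \eqref{E:asymp} and \eqref{E:param}.
\item There are $\eps_0,C>0$, depending only on $d,p,\omega,c$, such that if $\|u_+\|_{H^1}\leq\eps_0$, then one can take $T_0=0$, and the norm in \eqref{E:asymp} is at most $C\|u_+\|_{H^1}^{1/2}$ for all $t\geq0$.
\end{enumerate}
\end{theorem}

For $p<1+\frac4d$ the solution extends to all $t\in\R$. Part (2) says that every small free wave is emitted by some small perturbation of the soliton.

As in \cite{Me,N,MM}, we solve \eqref{nls} backward from a large time $T$ and let $T\to\infty$. We make no attempt to estimate the interaction between soliton and radiation in a strong norm. Instead we show, following the idea of \cite{N}, that the remainder $r(t)=u(t)-U(t)u_+$ is almost orthogonal to $U(t)u_+$ for large $t$, uniformly in $T$. The conservation laws then split, so that $r(t)$ has almost the mass and energy of the soliton. The errors tend to zero at no particular rate. This is enough, because they are never integrated over a long time interval.

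The conservation laws do not see the position of the soliton, which could run off to infinity as $T\to\infty$. For $p>1+\frac4d$ they also miss one unstable direction. We control these finitely many parameters with Brouwer's theorem, in the manner of C\^ote--Martel--Merle \cite{CMM}.

When $d=2$, the almost orthogonality is borderline because free waves decay only like $t^{-1}$. In \cite{HT} the missing decay comes from an interaction Morawetz estimate. No such global bound can hold in the presence of a soliton. We use instead the fact that the rays $x/t=\text{const}$ that meet a concentration of mass form a set of small measure.

We do not claim that the solution is unique, or that $y(t)-ct$ converges. The proof does not reach $d=1$, where the set of rays just mentioned need not be small, or $p=1+\frac4d$, where the coercivity degenerates. It is also limited to one soliton, since global conservation laws cannot prevent several solitons from exchanging mass and momentum.

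\medskip

\noindent\textbf{Notation.} We write $(f,g)=\int f\bar g\,dx$ and $\la f,g\ra=\Re(f,g)$, and use the same symbols for the $H^1$--$H^{-1}$ pairing. The action is
$$S(u)=E(u)+M(u)=\tfrac12\|u\|_{H^1}^2-\tfrac1{p+1}\|u\|_{L^{p+1}}^{p+1}.$$
The hypotheses of Theorem \ref{T:main} on $d$ and $p$ are in force throughout.

\section{Weak decay estimates}\label{S:weak}

The next lemma applies to every solution that is bounded in $H^1$. For $d\geq3$ it is the dispersive argument of \cite{N}. For $d=2$ a bound of this form was proved in \cite{HT} for the defocusing equation. Our 2-d proof uses cutoffs in $x/t$ and a covering of the set where $u$ is large by boundedly many balls. Both devices are familiar; see \cite{HJW} for a recent use of them in a different problem.

\begin{lemma}[Weak decay bound]\label{L:weak}
There is $\beta=\beta(d,p)>0$ with the following property. Let $K\geq1$ and $\hat\psi\in C_c^\infty(\R^d)$. If $1\leq t_1\leq t_2$ and $u$ is a solution on $[t_1,t_2]$ with $\sup_t\|u(t)\|_{H^1}\leq K$, then
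$$
\big|\big(U(-t_2)u(t_2)-U(-t_1)u(t_1),\psi\big)\big|\leq C(K,\psi)\,t_1^{-\beta}.
$$
\end{lemma}

\begin{proof}
Implicit constants may depend on $K$ and $\psi$. For every test function $\varphi\in C^1([t_1,t_2];\mathcal S(\R^d))$, the equation gives
\begin{equation}\label{E:test}
\frac{d}{dt}(u,\varphi)=i\big(F(u),\varphi\big)+i\big(u,(i\partial_t+\Delta)\varphi\big).
\end{equation}
Put $\phi(t)=U(t)\psi$. By \eqref{E:test}, we have to bound $\int_{t_1}^{t_2}(F(u),\phi)\,dt$.

Suppose first that $d\geq3$. If $p\geq2$, then $\|F(u)\|_{L^1}\lesssim1$ and $\|\phi(t)\|_{L^\infty}\lesssim t^{-d/2}$. If $p<2$, then $\|F(u)\|_{L^{2/p}}=\|u\|_{L^2}^p$, and the norm of $\phi(t)$ in the dual space is $O(t^{-d(p-1)/2})$. Both rates are integrable, since $d\geq3$ and $p>1+\frac2d$.

Now let $d=2$, so that $p>2$. By summing over dyadic intervals, it suffices to bound the integral over $I=[T,T']$ by $CT^{-\beta}$, where $1\leq T\leq T'\leq2T$. We have $(x+2it\nabla)\phi=U(t)(x\psi)$, so the dispersive estimate gives
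\begin{equation}\label{E:phi}
|\phi(t,x)|+|(x+2it\nabla)\phi(t,x)|\lesssim t^{-1}.
\end{equation}
Since $\hat\psi$ has compact support, integration by parts gives a number $\Lambda=\Lambda(\psi)\geq1$ such that
\begin{equation}\label{E:far}
|\phi(t,x)|\lesssim t^{-2}\qquad\text{for }|x|\geq\Lambda t,\ t\geq 1 .
\end{equation}
Let $\lambda=T^{-1/24}$ and tile $\R^2$ by unit squares. Call a square $\Gamma$ \emph{active at time $t$} if it meets $B(0,2\Lambda T)$ and $\|u(t)\|_{L^2(\Gamma)}>\lambda$.

\smallskip

\noindent\emph{Step 1: few rays meet active squares.} Fix $\zeta\in C_c^\infty(B(0,2))$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B(0,1)$. By local conservation of mass, there is $C_0\geq1$ such that
$$
\Big|\frac d{dt}\int\zeta\Big(\frac{x-z}{R}\Big)|u|^2\,dx\Big|
=\frac2R\Big|\int(\nabla\zeta)\Big(\frac{x-z}{R}\Big)\cdot\Im(\bar u\nabla u)\,dx\Big|\leq\frac{C_0K^2}{R}
$$
for all $z$ and $R$. Take $R=2C_0K^2\lambda^{-2}T^{1/2}$. Cover $I$ by the intervals $I_j=I\cap[s_j,s_j+T^{1/2}]$, where $s_j=T+jT^{1/2}\in I$. There are at most $T^{1/2}+1$ of them.

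If the square with center $z$ is active at some time in $I_j$, the last inequality shows that
$$\int_{B(z,2R)}|u(s_j)|^2\,dx\geq\tfrac12\lambda^2 .$$
Among all such centers choose a maximal $4R$-separated set $\mathcal Z_j$. The balls $B(z,2R)$, $z\in\mathcal Z_j$, are disjoint, so $\#\mathcal Z_j\leq2K^2\lambda^{-2}$. By maximality, every square that is active at some time in $I_j$ lies in a ball $B(z,5R)$ with $z\in\mathcal Z_j$. For $x$ in this ball and $t\in I_j$,
$$
\Big|\frac xt-\frac z{s_j}\Big|\leq\frac{5R}T+\frac{(2\Lambda T+1)T^{1/2}}{T^2}\leq\ell:=(5+3\Lambda)\frac RT .
$$
Note that $T^{-1/2}\leq\ell\lesssim\lambda^{-2}T^{-1/2}$.

The set $\Sigma=\bigcup_j s_j^{-1}\mathcal Z_j$ has $O(\lambda^{-2}T^{1/2})$ points. Mollify the indicator function of its $2\ell$-neighborhood at scale $\ell$. This gives $\chi\in C_c^\infty(\R^2)$ with $0\leq\chi\leq1$, $|\nabla^k\chi|\lesssim\ell^{-k}$ for $k=1,2$, and
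\begin{equation}\label{E:supp}
|\supp\chi|\lesssim\lambda^{-2}T^{1/2}\ell^2\lesssim\lambda^{-6}T^{-1/2}=T^{-1/4}.
\end{equation}
Moreover, $\chi(x/t)=1$ whenever $t\in I$ and $x$ lies in a square that is active at time $t$. We split
$$\phi=\phi_1+\phi_2,\qquad\phi_1=\chi(x/t)\phi .$$

\smallskip

\noindent\emph{Step 2: the contribution of $\phi_1$.} By \eqref{E:supp}, $\phi_1(t)$ is supported in a set of measure $O(T^{7/4})$. Hence \eqref{E:phi} gives $\|\phi_1(t)\|_{L^2}\lesssim T^{-1/8}$. A direct calculation shows that
$$
(i\partial_t+\Delta)\phi_1=t^{-2}(\Delta\chi)(x/t)\,\phi-it^{-2}(\nabla\chi)(x/t)\cdot(x+2it\nabla)\phi .
$$
Since $\ell^{-1}+\ell^{-2}\lesssim T$, it follows in the same way that $\|(i\partial_t+\Delta)\phi_1\|_{L^2}\lesssim T^{-1-1/8}$. Integrating \eqref{E:test} with $\varphi=\phi_1$, we find
$$\Big|\int_I(F(u),\phi_1)\,dt\Big|\lesssim T^{-1/8}.$$

\smallskip

\noindent\emph{Step 3: the contribution of $\phi_2$.} Let $\sigma=\min(p-2,2)>0$. If $\|u(t)\|_{L^2(\Gamma)}\leq\lambda$, the Gagliardo--Nirenberg inequality on $\Gamma$ gives
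$$
\int_\Gamma|u|^p\,dx\lesssim\|u\|_{L^2(\Gamma)}^2\|u\|_{H^1(\Gamma)}^{p-2}\lesssim\lambda^\sigma\|u\|_{H^1(\Gamma)}^2 .
$$
The function $\phi_2(t)$ vanishes on the active squares. On squares that do not meet $B(0,2\Lambda T)$ we use \eqref{E:far}. Summing over the squares,
$$\int_I|(F(u),\phi_2)|\,dt\lesssim T\big(T^{-1}\lambda^\sigma+T^{-2}\big)\lesssim T^{-\sigma/24}.$$
The lemma follows for $d=2$ with $\beta=\sigma/24$.
\end{proof}

\section{Decoupling of the radiation}

From now on $u_+\in H^1$ is fixed and nonzero (if $u_+=0$, the soliton itself proves the theorem). For a solution $u$ we write
$$v(t)=U(t)u_+,\qquad r=u-v,\qquad h=F(r)-F(u).$$
Then
\begin{equation}\label{E:r}
i\partial_tr+\Delta r+F(r)=h .
\end{equation}
The splitting of conserved quantities along a weak limit is standard; see \cite{N,T}. We need it in a form that is uniform in the time and the place at which the final data are imposed.

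\begin{lemma}[Almost conservation for the remainder]\label{L:dec}
Let $K\geq1$ and let $\mathcal K\subset H^1$ be compact. There is a continuous nonincreasing function $\eta:[0,\infty)\to(0,\infty)$, tending to $0$ at infinity, with the following property. Suppose that $0\leq t\leq T$ and that $u$ is a solution on $[t,T]$ with
\begin{equation}\label{E:class}
\sup_{t\leq s\leq T}\|r(s)\|_{H^1}\leq K,\qquad r(T)=w(\cdot-z)\quad\text{for some }w\in\mathcal K,\ z\in\R^d .
\end{equation}
Then
$$|M(r(t))-M(w)|+|S(r(t))-S(w)|+\|h(t)\|_{H^{-1}}\leq\eta(t).$$
If $\|u_+\|_{H^1}\leq1$, we may take $\eta\leq C(d,p,K)\|u_+\|_{H^1}$.
\end{lemma}

\begin{proof}
Let $\hat\psi\in C_c^\infty$. Since $(r(t),U(t)\psi)=(U(-t)u(t)-u_+,\psi)$, Lemma \ref{L:weak} gives, for $t\geq1$,
$$|(r(t),U(t)\psi)|\leq|(w(\cdot-z),U(T)\psi)|+Ct^{-\beta}.$$
The first term on the right tends to $0$ as $T\to\infty$, uniformly in $z\in\R^d$ and $w\in\mathcal K$. This follows from the dispersive estimate, because $\mathcal K$ can be approximated in $L^2$ to any accuracy by finitely many functions in $C_c^\infty$.

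The functions $\psi$ are dense in $H^{-1}$, and $r$ is bounded in $H^1$. Hence, for each $g\in H^{-1}$, we have $(r(t),U(t)g)\to0$ as $t\to\infty$, uniformly over all $T\geq t$ and all $u$ satisfying \eqref{E:class}. We apply this to $g=u_+$ and $g=(1-\Delta)u_+$. Also $\|v(t)\|_{L^{p+1}}\to0$, by density and the dispersive estimate.

Let $\gamma(\tau)$ be the supremum of
$$|\la r(t),v(t)\ra|+|\la r(t),(1-\Delta)v(t)\ra|+\|v(t)\|_{L^{p+1}}$$
over all $T\geq t\geq\tau$ and all $u$ satisfying \eqref{E:class}. Then $\gamma$ is nonincreasing, $\gamma(\tau)\to0$, and $\gamma\leq C(d,p,K)\|u_+\|_{H^1}$.

For $s\in[t,T]$, expanding $u=r+v$ gives
\begin{align*}
M(u(s))&=M(r(s))+M(u_+)+O(\gamma(t)),\\
S(u(s))&=S(r(s))+\tfrac12\|u_+\|_{H^1}^2+O(\gamma(t)).
\end{align*}
The left sides do not depend on $s$, and we compare $s=t$ with $s=T$. Moreover,
\begin{equation}\label{E:h}
\|h\|_{H^{-1}}\lesssim\|h\|_{L^{(p+1)/p}}\lesssim\big(\|r\|_{H^1}+\|v\|_{H^1}\big)^{p-1}\|v\|_{L^{p+1}} .
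\end{equation}
So the quantity to be estimated is at most $C\gamma(t)$, where $C$ depends only on $d$, $p$, $K$ and an upper bound for $\|u_+\|_{H^1}$. It remains to set
$$\eta(t)=C\int_{t-1}^t\gamma(\max(s,0))\,ds+e^{-t}\|u_+\|_{H^1}.\qedhere$$
\end{proof}

\section{Coercivity and modulation}

This section collects the facts about the flow near $Q$ that we need. They are all standard. We state the cited results and include the short derivations of the rest. Constants in this section depend only on $d$ and $p$.

We use the local theory in the following form (\cite{Ka}; see also \cite[Theorem 4.4.1 and Proposition 4.2.9]{C}). Every datum in $H^1$ generates a maximal solution, which continues as long as its $H^1$ norm stays bounded. This solution depends continuously on the datum in $C(J;H^1)$, for each compact subinterval $J$ of its lifespan. Uniqueness holds among distributional solutions in $L^\infty(J;H^1)\cap W^{1,\infty}(J;H^{-1})$.

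For $\eps=\eps_1+i\eps_2$ with $\eps_1,\eps_2$ real, put $L\eps=L_+\eps_1+iL_-\eps_2$, where
$$L_+=-\Delta+1-pQ^{p-1},\qquad L_-=-\Delta+1-Q^{p-1}.$$
Let $\alpha=\min(1,p-1)$. Taylor's formula and the Sobolev inequality give, for $\|\eps\|_{H^1}\leq1$,
\begin{equation}\label{E:taylor}
\begin{gathered}
\|S'(Q+\eps)-L\eps\|_{H^{-1}}\lesssim\|\eps\|_{H^1}^{1+\alpha},\\
S(Q+\eps)=S(Q)+\tfrac12\la L\eps,\eps\ra+O\big(\|\eps\|_{H^1}^{2+\alpha}\big).
\end{gathered}
\end{equation}

The function $Q$ is smooth, and it decays exponentially together with its derivatives. The following properties hold for all the exponents that we consider.
\begin{itemize}
\item Both $L_\pm$ have essential spectrum $[1,\infty)$. The operator $L_-$ is nonnegative, with kernel $\R Q$. The operator $L_+$ has exactly one negative eigenvalue, which is simple, and its kernel is spanned by $\partial_1Q,\dots,\partial_dQ$. See \cite{W1,Kw,CGNT}.
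\item If $p>1+\frac4d$, there are $e_0>0$ and nonzero real functions $Y_1,Y_2\in H^2$ with
\begin{equation}\label{E:Y}
L_+Y_1=e_0Y_2,\qquad L_-Y_2=-e_0Y_1 .
\end{equation}
See \cite{Gr,CMM}.
\end{itemize}
No other spectral information is used. It follows from \eqref{E:Y} that
\begin{equation}\label{E:Yorth}
\la Y_2,\partial_jQ\ra=0,\qquad\la Y_1,Q\ra=0 .
\end{equation}
We will impose the orthogonality conditions
\begin{equation}\label{E:orth}
\la\eps,\partial_jQ\ra=0\quad(1\leq j\leq d),\qquad\la\eps,iQ\ra=0 .
\end{equation}
The next lemma goes back to Weinstein \cite{W1} in the subcritical case. For the supercritical case see \cite{DR,CMM}.

\begin{lemma}[Coercivity]\label{L:coer}
Let $G=Q$ if $p<1+\frac4d$, and $G=Y_2$ if $p>1+\frac4d$. If $\eps\in H^1$ satisfies \eqref{E:orth}, then
$$\|\eps\|_{H^1}^2\lesssim\la L\eps,\eps\ra+\la\eps_1,G\ra^2 .$$
\end{lemma}

\begin{proof}
Since $\eps_2\perp Q$, we have $\la L_-\eps_2,\eps_2\ra\gtrsim\|\eps_2\|_{H^1}^2$.

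To treat $\eps_1$, we find a real function $X$ such that $L_+X$ is a multiple of $G$ and $\mu:=-\la L_+X,X\ra>0$. If $p<1+\frac4d$, take $X=\frac2{p-1}Q+x\cdot\nabla Q$. Then $L_+X=-2Q$ and $\mu=2(\frac2{p-1}-\frac d2)\|Q\|_{L^2}^2>0$. If $p>1+\frac4d$, take $X=Y_1$. Then $\mu=\la L_-Y_2,Y_2\ra$, which is positive because $L_-\geq0$ and $L_-Y_2\neq0$. After subtracting an element of $\ker L_+$, we may assume $X\perp\ker L_+$.

Let $g$ be an eigenfunction for the negative eigenvalue of $L_+$. Since $\mu>0$, we have $\la X,g\ra\neq0$, so we can choose $s\in\R$ with $f:=\eps_1-sX\perp g$. Then $f$ is orthogonal to $g$ and to $\ker L_+$, whence $\la L_+f,f\ra\geq c_1\|f\|_{H^1}^2$ for some $c_1>0$. Therefore
\begin{align*}
\la L_+\eps_1,\eps_1\ra&=\la L_+f,f\ra+\mu s^2+2s\la\eps_1,L_+X\ra\\
&\geq c_1\|f\|_{H^1}^2+\tfrac12\mu s^2-C\la\eps_1,G\ra^2 .
\end{align*}
Since $\|\eps_1\|_{H^1}^2\lesssim\|f\|_{H^1}^2+s^2$, the lemma follows.
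\end{proof}

Let $\mathcal O=\{e^{i\theta}Q(\cdot-y):\theta\in\R,\ y\in\R^d\}$. By the implicit function theorem, there is $\rho\in(0,1)$ such that every $r$ in the open set
$$\mathcal N=\{r\in H^1:\dist_{H^1}(r,\mathcal O)<\rho\}$$
can be written as
\begin{equation}\label{E:decomp}
r=e^{i\theta}(Q+\eps)(\cdot-y),
\end{equation}
where $\eps$ satisfies \eqref{E:orth} and $\|\eps\|_{H^1}\lesssim\dist_{H^1}(r,\mathcal O)$. The triple $(y,e^{i\theta},\eps)$ depends continuously on $r$. Any decomposition \eqref{E:decomp} that satisfies \eqref{E:orth} and $\|\eps\|_{H^1}<\rho$ coincides with this one. If $r\in C(I;\mathcal N)\cap C^1(I;H^{-1})$, then $y$ and a continuous choice of $\theta$ are $C^1$ functions of time.

For $p>1+\frac4d$ we put
$$a_\pm=\la\eps_1,Y_2\ra\mp\la\eps_2,Y_1\ra .$$

\begin{lemma}[Modulation equations]\label{L:mod}
If $\rho$ is small enough and $r\in C(I;\mathcal N)\cap C^1(I;H^{-1})$ solves \eqref{E:r}, then
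\begin{equation}\label{E:mod}
|y'|+|\theta'-1|\lesssim\|\eps\|_{H^1}+\|h\|_{H^{-1}} .
\end{equation}
If $p>1+\frac4d$, then also
\begin{equation}\label{E:apm}
|a_\pm'\mp e_0a_\pm|\lesssim\|\eps\|_{H^1}^{1+\alpha}+\|h\|_{H^{-1}} .
\end{equation}
\end{lemma}

\begin{proof}
Inserting \eqref{E:decomp} into \eqref{E:r} and using \eqref{E:taylor}, we get
$$
\partial_t\eps=L_-\eps_2-iL_+\eps_1-i(\theta'-1)(Q+\eps)+y'\cdot\nabla(Q+\eps)+\mathcal R,
$$
with $\|\mathcal R\|_{H^{-1}}\lesssim\|\eps\|_{H^1}^{1+\alpha}+\|h\|_{H^{-1}}$.

Pair this equation with $\partial_jQ$ and with $iQ$. The left side drops out by \eqref{E:orth}. What remains is a linear system for $(y',\theta'-1)$ whose matrix is within $O(\|\eps\|_{H^1})$ of a fixed invertible diagonal matrix. This gives \eqref{E:mod}.

Next pair the equation with $Y_2$ and with $iY_1$. By \eqref{E:Yorth}, the terms $-i(\theta'-1)Q$ and $y'\cdot\nabla Q$ do not contribute. By \eqref{E:Y} and \eqref{E:mod},
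$$\la\eps_1,Y_2\ra'=-e_0\la\eps_2,Y_1\ra,\qquad\la\eps_2,Y_1\ra'=-e_0\la\eps_1,Y_2\ra,$$
up to errors bounded by the right side of \eqref{E:apm}. Adding and subtracting these equations gives \eqref{E:apm}.
\end{proof}

\section{The shooting argument}

We now prove Theorem \ref{T:main}. The transformation
$$u(t,x)\mapsto e^{i(c\cdot x/2-|c|^2t/4)}\,\omega^{1/(p-1)}u\big(\omega t,\sqrt\omega\,(x-ct)\big)$$
preserves \eqref{nls} and maps the set of $H^1$ free waves onto itself. It changes $H^1$ norms by a factor that is bounded above and below uniformly in time. We may therefore assume that $\omega=1$ and $c=0$.

The two ranges of $p$ are treated together, with the following conventions. Let $\overline B$ be the closed unit ball of $\R^d$.
\begin{itemize}
\item If $p>1+\frac4d$, put $D=\overline B\times[-1,1]$, $Z=Y_2/\|Y_2\|_{L^2}^2$ and $\kappa=e_0/2$. By \eqref{E:Yorth}, $\eps=bZ$ satisfies \eqref{E:orth} for every $b\in\R$, and it has $a_+=a_-=b$.
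\item If $p<1+\frac4d$, put $D=\overline B$, $Z=0$, $b=0$ and $\kappa=1$. Everything said below about $a_\pm$ and about second components is then to be omitted.
\end{itemize}

Let $\eta$ be given by Lemma \ref{L:dec} with $K=\|Q\|_{H^1}+1$ and $\mathcal K=\{Q+bZ:|b|\leq1\}$. We need a majorant of $\sqrt\eta$ that does not decrease too quickly. Define
$$\delta(t)=e^{-\kappa t}\sqrt{\eta(0)}+\kappa\int_0^te^{-\kappa(t-s)}\sqrt{\eta(s)}\,ds .$$
Then $\delta'=\kappa(\sqrt\eta-\delta)$. Since $\eta$ is nonincreasing and tends to $0$,
\begin{equation}\label{E:delta}
\eta\leq\delta^2\leq\eta(0),\qquad-\kappa\delta\leq\delta'\leq0,\qquad\lim_{t\to\infty}\delta(t)=0 .
\end{equation}

We will choose first a large constant $A\geq2\|Z\|_{H^1}+1$, and then a small constant $\delta_*$ with $A\delta_*\leq\rho/2$. Both depend only on $d$ and $p$. Below, $C$ denotes constants that depend only on $d$ and $p$, and not on $A$. Fix any $T_0\geq0$ with $\delta(T_0)\leq\delta_*$.

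For $T>T_0$ and $\xi=(\xi_1,\xi_2)\in D$, let $u$ be the maximal solution with
$$u(T)=v(T)+(Q+bZ)(\cdot-z),\qquad z=(1+T)\xi_1,\quad b=\delta(T)\xi_2 .$$
As long as $r=u-v$ stays in $\mathcal N$, decompose it as in \eqref{E:decomp} and set
$$q(t)=(q_1(t),q_2(t))=\Big(\frac{y(t)}{1+t},\ \frac{a_-(t)}{\delta(t)}\Big).$$
At time $T$ we have $y=z$ and $\eps=bZ$, so $q(T)=\xi$.

Let $t_*=t_*(\xi)$ be the infimum of those $t\in[T_0,T]$ such that $u$ exists on $[t,T]$ and
\begin{equation}\label{E:boot}
r(s)\in\mathcal N,\qquad\|\eps(s)\|_{H^1}\leq A\delta(s),\qquad q(s)\in D\qquad\text{for all }s\in[t,T].
\end{equation}
The time $t=T$ qualifies. Since \eqref{E:boot} bounds $u$ in $H^1$ and keeps $r$ within $\rho/2$ of $\mathcal O$, it also holds for $t=t_*$. For the same reason, $u$ exists and $r\in\mathcal N$ on a neighborhood of $[t_*,T]$.

Lemma \ref{L:dec} applies at each $t\in[t_*,T]$, with $w=Q+bZ$. Together with \eqref{E:delta} it gives, on this interval,
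\begin{equation}\label{E:cons}
|M(Q+\eps)-M(w)|+|S(Q+\eps)-S(w)|+\|h\|_{H^{-1}}\leq\delta^2 .
\end{equation}
Consequently, for $\delta_*$ small in terms of $A$, Lemma \ref{L:mod} gives
\begin{equation}\label{E:odes}
|y'|\leq\tfrac12,\qquad|a_\pm'\mp e_0a_\pm|\leq\tfrac14e_0\delta\qquad\text{on }[t_*,T].
\end{equation}

\medskip

\noindent\textbf{Assertion 1}. For a suitable choice of $A$ and $\delta_*$, we have $\|\eps(t)\|_{H^1}\leq\frac12A\delta(t)$ on $[t_*,T]$.

\smallskip

\noindent\textit{Proof of Assertion 1}. We first bound $\la\eps_1,G\ra$, where $G$ is as in Lemma \ref{L:coer}. If $p<1+\frac4d$, then $w=Q$, and the mass estimate in \eqref{E:cons} gives
$$|\la\eps_1,Q\ra|\leq\delta^2+\tfrac12\|\eps\|_{L^2}^2\leq(1+A^2)\delta^2\leq\delta .$$
If $p>1+\frac4d$, we integrate the equation for $a_+$ in \eqref{E:odes} backward from $T$. Since $\delta$ is nonincreasing,
$$|a_+(t)|\leq e^{-e_0(T-t)}|b|+\frac{e_0}4\int_t^Te^{-e_0(s-t)}\delta(s)\,ds\leq2\delta(t).$$
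Also $|a_-|\leq\delta$ by \eqref{E:boot}. Hence $|\la\eps_1,Y_2\ra|=\frac12|a_++a_-|\leq2\delta$.

Next, \eqref{E:taylor} gives $S(w)\leq S(Q)+Cb^2\leq S(Q)+C\delta(t)^2$. Using \eqref{E:cons} and \eqref{E:taylor} once more,
$$\la L\eps,\eps\ra\leq C\delta^2+C\|\eps\|_{H^1}^{2+\alpha}.$$
Lemma \ref{L:coer} now yields $\|\eps\|_{H^1}^2\leq C\delta^2+C\|\eps\|_{H^1}^{2+\alpha}$. If $A\delta_*$ is small, the last term can be absorbed. So $\|\eps\|_{H^1}\leq C_1\delta$ with $C_1$ independent of $A$, and we take $A\geq2C_1$. \qed

\medskip

\noindent\textbf{Assertion 2}. Suppose that $t\in[t_*,T]$, $t>T_0$ and $q(t)\in\partial D$. Then $q(s)\notin D$ for all $s<t$ sufficiently close to $t$.

\smallskip

\noindent\textit{Proof of Assertion 2}. If $|q_1(t)|=1$, then \eqref{E:odes} gives
$$\frac12\frac d{dt}|q_1|^2=\frac{q_1\cdot y'-1}{1+t}<0 .$$
If $|q_2(t)|=1$, then \eqref{E:odes} and \eqref{E:delta} give
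$$\frac12\frac d{dt}q_2^2=\frac{a_-a_-'}{\delta^2}-\frac{\delta'}\delta\leq-e_0+\frac{e_0}4+\frac{e_0}2<0 .$$
In either case, the component in question has modulus greater than $1$ at slightly earlier times. \qed

\medskip

\noindent\textbf{Assertion 3}. For every $T>T_0$ there is $\xi\in D$ with $t_*(\xi)=T_0$.

\smallskip

\noindent\textit{Proof of Assertion 3}. Suppose that $t_*(\xi)>T_0$ for all $\xi\in D$. By Assertion 1, the only condition in \eqref{E:boot} that can fail just before $t_*$ is the last one. Hence
$$\Phi(\xi):=q(t_*(\xi))\in\partial D .$$
By Assertion 2, $q(t)$ lies in the interior of $D$ for $t_*<t\leq T$, and outside $D$ for $t$ slightly less than $t_*$. In particular, if $\xi\in\partial D$, then $t_*=T$ and $\Phi(\xi)=\xi$.

We check that $t_*$ is continuous at each $\xi\in D$. If $t_*(\xi)<t'\leq T$, then the conditions \eqref{E:boot} hold with room to spare on the compact interval $[t',T]$. By continuous dependence they hold there for nearby parameters $\tilde\xi$, so $t_*(\tilde\xi)\leq t'$. If instead $t''$ is slightly less than $t_*(\xi)$, then $q(t'')\notin D$. This persists for nearby $\tilde\xi$, so $t_*(\tilde\xi)\geq t''$.

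Thus $t_*$ is continuous, and so is $\Phi$. But then $\Phi$ is a retraction of $D$ onto $\partial D$. Since $D$ is homeomorphic to a closed ball, this contradicts Brouwer's theorem. \qed

\medskip

Apply Assertion 3 with $T=T_n=T_0+n$. We obtain solutions $u_n$ on $[T_0,T_n]$ such that
\begin{equation}\label{E:un}
\begin{gathered}
u_n(t)=v(t)+e^{i\theta_n(t)}(Q+\eps_n(t))(\cdot-y_n(t)),\\
\|\eps_n(t)\|_{H^1}\leq A\delta(t),\qquad|y_n(t)|\leq1+t .
\end{gathered}
\end{equation}
The bound on $y_n(t)$ is what keeps the soliton from disappearing in the weak limit.

\medskip

\noindent\textbf{Assertion 4}. There is a solution $u$ on $[T_0,\infty)$ with
$$\dist_{H^1}(u(t)-v(t),\mathcal O)\leq A\delta(t)\qquad\text{for all }t\geq T_0 .$$

\smallskip

\noindent\textit{Proof of Assertion 4}. The passage to the limit is done as in \cite{N,HT}. The functions $u_n$ are uniformly bounded in $H^1$, and by the equation they are uniformly Lipschitz in time with values in $H^{-1}$. The Arzel\`a--Ascoli theorem and a diagonal argument give a subsequence along which $u_n(t)\rightharpoonup u(t)$ in $H^1$ for every $t\geq T_0$. The limit $u$ is bounded in $H^1$ and Lipschitz in $H^{-1}$.

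By the Rellich theorem, $F(u_n(t))\to F(u(t))$ in $L^1_{\mathrm{loc}}$ for each $t$. Dominated convergence in $t$ then shows that $u$ satisfies \eqref{nls} in the sense of distributions. By uniqueness, $u$ agrees with the maximal solution issued from $u(T_0)$ for as long as the latter exists. That solution is therefore bounded in $H^1$, and so it exists on all of $[T_0,\infty)$.

Now fix $t\geq T_0$. By \eqref{E:un}, along a further subsequence we have $y_n(t)\to y_\infty$ and $e^{i\theta_n(t)}\to e^{i\theta_\infty}$. Weak lower semicontinuity of the norm gives
$$\|u(t)-v(t)-e^{i\theta_\infty}Q(\cdot-y_\infty)\|_{H^1}\leq\liminf_{n\to\infty}\|\eps_n(t)\|_{H^1}\leq A\delta(t),$$
as claimed. \qed

\medskip

We can now complete the proof of Theorem \ref{T:main}. By Assertion 4, $r=u-v$ stays in $\mathcal N$ on $[T_0,\infty)$. Its decomposition \eqref{E:decomp} provides $C^1$ functions $y$ and $\theta$ with
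\begin{equation}\label{E:final}
\|u(t)-v(t)-e^{i\theta(t)}Q(\cdot-y(t))\|_{H^1}=\|\eps(t)\|_{H^1}\leq CA\delta(t).
\end{equation}
Since $\delta(t)\to0$, this is \eqref{E:asymp}. By \eqref{E:h} we also have $\|h(t)\|_{H^{-1}}\to0$, so \eqref{E:mod} gives $y'(t)\to0$ and $\theta'(t)\to1$. This is \eqref{E:param}, and part (1) is proved.

If $\|u_+\|_{H^1}\leq1$, then Lemma \ref{L:dec} and \eqref{E:delta} give $\delta(t)\leq C\|u_+\|_{H^1}^{1/2}$ for all $t\geq0$. For $\|u_+\|_{H^1}$ small enough we thus have $\delta(0)\leq\delta_*$, and we may take $T_0=0$. Part (2) then follows from \eqref{E:final}. \qed

\end{document}
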